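\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\p}{\mathbb P}
\newcommand{\C}{\mathbb C}
\renewcommand{\O}{\mathcal O}
\newcommand{\I}{\mathcal I}
\newcommand{\A}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\Tri}{\operatorname{Trisec}}

\begin{document}
\title{Trisecant lines to manifolds of small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

We determine the trisecant variety of every projective manifold whose dimension is at least three times its codimension.

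Let $X\subset\p^N$ be a smooth, irreducible, non-degenerate complex variety of dimension $n$ and codimension $c\geq 2$. A line is {\it $k$-secant} to $X$ if it lies in $X$ or meets $X$ in a scheme of length at least $k$. Write $\Tri(X)$ for the union of the trisecant lines, and $Q(X)$ for the scheme cut out by the quadrics containing $X$. B\'ezout's Theorem gives $\Tri(X)\subseteq Q(X)$. The opposite inclusion is an existence problem: knowing only that no trisecant line passes through a point, one has to produce an equation of $X$.

By Zak's Theorem on Linear Normality \cite{Zak}, the secant lines fill $\p^N$ as soon as $N-1-3(c-1)>-2$. Gruson and Peskine conjectured in \cite[Section 5]{GP} that this is the first of a series of results. According to the first part of their conjecture, there is a number $\phi(k)$, independent of $n$ and $c$, such that the $k$-secant lines to a manifold lying on no hypersurface of degree less than $k$ fill $\p^N$ whenever
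\[N-1-(k+1)(c-1)>\phi(k).\]
For $k=3$ and $c=2$ the situation is understood through the work of Ran \cite{Ran}, Aure \cite{Aure} and Kwak \cite{Kwak}. Bogomolov and De Oliveira \cite{BO} met the same problem in their study of twisted symmetric differentials, and asked when $Q(X)$ can be recovered from tangent trisecant lines; see also \cite{DL}, which deals with complete intersections and with codimension two. We know of no proof of the conjecture for any $k\geq3$ in arbitrary codimension.

Here we prove this part of the conjecture for $k=3$, with $\phi(3)=2$. In fact Theorem \ref{main} shows that
\[n\geq 3c\quad\Longrightarrow\quad \Tri(X)=Q(X),\]
and that this variety is a normal complete intersection. As a consequence the number of independent quadrics through $X$ can be read off from the Chern classes of the normal bundle, Corollary \ref{chern}. In the same range we show that the triple locus of the projection of $X$ from a general point is irreducible or empty, Theorem \ref{triple}. For the double locus the corresponding result is due to Lopez and Ran \cite{LR}; the triple curve of a threefold in $\p^5$ is studied in \cite{DMS}.

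The quadrics are built from the cone of trisecant lines through a general point $p\in\Tri(X)$. A hyperplane tangent to $\Tri(X)$ at $p$ propagates along this cone and gives hyperplanes tangent to $X$ along a subvariety $Z$ of dimension at least $c$. Regarding them as the polar hyperplanes of an unknown quadric, we get a many-valued function of degree two on the join of $Z$ and $X$, which is $\p^N$. The central result, Theorem \ref{vanishing}, implies that all its branches vanish on $X$, so that their average is an equation of $X$. The hypothesis $n\geq 3c$ serves mainly to make a certain fibre product irreducible. The estimates needed for this are obtained in Section \ref{triples} from the Theorem on Tangencies.

We do not treat $k\geq 4$, nor the second part of the conjecture, which concerns the extremal cases. The best value of $\phi(3)$ lies between $-1$ and $2$, see Remark \ref{sharp}.

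\section{Notation and preliminary results}\label{prel}

Throughout, $X\subset\p^N=\p(W)$ is as above and
\[c\geq 2,\qquad n\geq 3c,\qquad \delta:=n-c+1.\]
Projective spaces and bundles parametrize one-dimensional subspaces. We use the same letter for a point and for a vector representing it. A line $\ell$ is $\p(L)$ with $L\subset W$, and the spaces $L$ form the tautological bundle $\cL$. For $x\in X$ let $T_x\subset W$ be the tangent space to the cone over $X$. If $\cN$ is the normal bundle of $X$, the annihilators $T_x^\perp\subset W^*$ form the subbundle $\cN^*(1)\subset W^*\otimes\O_X$. Subspaces of the tangent space to $\p^N$ at $p$ are identified with subspaces of $W$ containing $p$.

We shall use three classical results.

\begin{Theorem}\label{classical}\
\begin{enumerate}
\item {\rm (Zak, \cite[Chapter I]{Zak})} The locus along which a hyperplane is tangent to $X$ has dimension at most $c-1$.
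\item {\rm (Landman, \cite[Theorem 2.4]{Ein})} If this locus has dimension $d>0$ for a general tangent hyperplane, then $n-d$ is even.
\item {\rm (Barth, \cite{Barth})} For $2i\leq n-c$, hence for $i\leq c$, the space $H^{2i}(X,\mathbb Q)$ is spanned by the $i$-th power of the hyperplane class.
\end{enumerate}
\end{Theorem}

\begin{Definition}(cf.\ \cite{GP})
Let $\A_k$ be the projective scheme of all $(\ell;x_1,\ldots,x_k)$ such that $x_i\in\ell$ and the divisor $x_1+\cdots+x_k$ of the line $\ell$ is a subscheme of $X$. Thus $\A_2$ is the blow-up of $X\times X$ along the diagonal. We regard $\eta\in\A_2$ also as a subscheme of $X$ of length two, and set
\[K(\eta)=\{h\in W^*: h_{|\eta}\in H^0(\eta,\cN^*(1))\},\qquad k(\eta)=\dim K(\eta),\]
where $h$ is viewed as a constant section of $W^*\otimes\O_X$. For $\eta=y+z$ with $y\neq z$ this is $(T_y+T_z)^\perp$.
\end{Definition}

\begin{Lemma}\label{critical}
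For every $k\geq1$ the set $\{\eta\in\A_2:k(\eta)\geq k\}$ has dimension at most $2n-c-2-k$.
\end{Lemma}

\begin{proof}
It is enough to show that $I=\{(\eta,[h]):h\in K(\eta)\}$ has dimension at most $2n-c-3$. The conormal variety $\mathcal C=\p(\cN^*(1))$ is smooth of dimension $N-1$, and the fibres of $\gamma:\mathcal C\to\p(W^*)$ have dimension at most $c-1$. Up to ordering, $I$ parametrizes the subschemes of length two of these fibres.

The locus where $\ker d\gamma$ has dimension $j$ has image of dimension at most $N-1-j$, so its own dimension is at most $N+c-2-j$. Adding $j-1$ for the choice of a direction in the kernel, we see that the non-reduced subschemes depend on at most $N+c-3$ parameters. The reduced ones depend on at most $N+c-2$ parameters. Equality forces the general fibre of $\gamma$ to have dimension $c-1$, and then $n\neq 3c$ by part (2) of Theorem \ref{classical}. Hence $\dim I\leq N+c-3$ if $n=3c$, and $\dim I\leq N+c-2$ if $n>3c$. In both cases $\dim I\leq 2n-c-3$.
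\end{proof}

Let $\cT=\{(y,q)\in X\times\p^N:q\in T_y\}$, a smooth variety of dimension $2n$, and let $\tau:\cT\to\p^N$ be the projection. The first assertion below is a special case of \cite[Theorem 1.3]{BO}.

\begin{Lemma}\label{tangent}
The map $\tau$ is surjective with connected fibres. If $Z\subseteq X$ is a closed subvariety of dimension at least $c$, then the spaces $\p(T_x)$, $x\in Z$, cover $\p^N$.
\end{Lemma}

\begin{proof}
For $q\neq y$ the image of $d\tau$ at $(y,q)$ is $T_y+II_y(q,T_y)$, where $II_y$ is the second fundamental form. A linear form killing it belongs to $K(\eta)$, where $\eta$ is the double point at $y$ on the line $\langle y,q\rangle$. By Lemma \ref{critical} the critical locus of $\tau$ has codimension at least two. So $\tau$ is surjective, and the finite part of its Stein factorization is unramified in codimension one. By purity of the branch locus it is an isomorphism.

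A general fibre of $\tau$ is thus a subvariety of $X$ of codimension $c$. Its class is a positive multiple of a power of the hyperplane class by Barth's Theorem, so it meets $Z$. The union of the $\p(T_x)$, $x\in Z$, is therefore dense, and it is closed.
\end{proof}

The next statement is close to Landsberg's results on quadrics in \cite{Lan}.

\begin{Proposition}\label{envelope}
The number $r=h^0(\I_X(2))$ is at most $c$, and $Q(X)$ is an irreducible normal complete intersection of codimension $r$.
\end{Proposition}

\begin{proof}
Let $\Lambda$ be the vertex of a quadric hypersurface containing $X$. If $x\in\Lambda\cap X$, the quadric contains all lines joining $x$ to points of $X$, hence also $\p(T_x)$. Lemma \ref{tangent} gives $\dim(\Lambda\cap X)\leq c-1$, so $\dim\Lambda\leq 2c-1$.

Take $s$ independent quadrics through $X$, with $1\leq s\leq c$. Their differentials are independent outside the union of the vertices of their linear combinations. This union has dimension at most $2c+s-2\leq N-s-2$. So the $s$ quadrics cut out a complete intersection which is smooth in codimension one. It is normal and connected, hence irreducible. If $s=c$ it equals $X$, and then $X$ lies on no further quadric.
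\end{proof}

\section{Qualitative properties of the variety of aligned triples}\label{triples}

Put $\A=\A_3$. The symmetric group on three letters acts on it. We have maps $x_i:\A\to X$, and we write $\A_x$ for the fibre of $x_1$ over $x$. Define
\[D_{ij}=\{x_i=x_j\},\qquad B_{ij}=\{k(x_i+x_j)\geq1\},\qquad B=B_{12}\cup B_{13}\cup B_{23}.\]
We start with a version of \cite[Lemma 1.9]{BO}.

\begin{Lemma}\label{collision}
Let $G\subseteq\A$ be an irreducible closed subvariety whose lines pass through a point $o$ and are not all equal. If neither $x_i$ nor $x_j$ is constantly equal to $o$ on $G$, then $G$ meets $D_{ij}$.
\end{Lemma}

\begin{proof}
Pull $\p(\cL)$ back to the normalization of a curve in $G$ with the same properties. On this ruled surface $o$ gives a section $\sigma$ with $\sigma^2=\deg\cL=-e<0$. Any other section is numerically $\sigma+\alpha f$, with $f$ a fibre and $\alpha\geq e$. Two such sections have intersection number at least $e$.
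\end{proof}

The following computation uses the local equations of \cite[Section 2]{GP}.

\begin{Lemma}\label{local}
Locally, $\A$ is defined by $2c$ equations in a variety smooth over $X$ of relative dimension $N+1=\delta+2c$. At a point $\xi\in\A$ with $k(x_2+x_3)=k$, the fibre of $x_1$ has dimension at most $\delta+k$. If $k=0$, then $x_1$ is smooth at $\xi$ of relative dimension $\delta$.
\end{Lemma}

\begin{proof}
Choose affine coordinates $(t,y)\in\C\times\C^{N-1}$ on a chart containing the three points, with $\ell=\{y=0\}$. Let $g=(g_1,\ldots,g_c)$ be equations of $X$ near these points. The lines near $\ell$ through $(t_1,y_1)\in X$ are given by $y=y_1+(t-t_1)b$. In the variables $b,t_2,t_3$, the scheme $\A$ is defined by
\begin{equation}\label{equations}
\frac{g(t,y_1+(t-t_1)b)}{t-t_1}\equiv 0\pmod{f},\qquad f=(t-t_2)(t-t_3).
\end{equation}
These are $2c$ equations, and it remains to see that their differential with respect to $b,t_2,t_3$ has corank at most $k$ at $\xi$.

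Let $\eta=x_2+x_3$, let $A=\O_\eta=\C[t]/(f)$, and write $g(t,0)=(t-t_1)fu$. The image of the differential is the subspace of $A^c$ spanned by the columns of $g_y(t,0)$, by $(t-t_3)u$ and by $(t-t_2)u$. Identify $A^c$ with its dual by pairing $\mu$ and $v$ to the coefficient of $t$ in $\mu\cdot v\in A=\C\oplus\C t$. Then $\mu$ kills the image exactly when $\mu\cdot g_y$ is a constant covector $h$ and $\mu\cdot u$ vanishes at $t_2$ and $t_3$. The last condition gives $(\mu\cdot u)f'=0$ in $A$, whether or not $t_2=t_3$. Therefore
\[\mu\cdot g_t=(t-t_1)f'\,(\mu\cdot u)=0\quad\text{in }A.\]
So $\mu\cdot dg=h\cdot dy$ along $\eta$, which means that the linear form $h\cdot y$ lies in $K(\eta)$. Since $dg$ has rank $c$, the map $\mu\mapsto h$ is injective.
\end{proof}

\begin{Remark}\label{vector}
At a point of $D_{23}$, the vector $\partial/\partial t_2-\partial/\partial t_3$ does not move $f$ to first order. By \eqref{equations} it is tangent to $\A$. It keeps the line fixed, it is transversal to $D_{23}$, and the transposition of $x_2$ and $x_3$ changes its sign. The same holds for the other $D_{ij}$.
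\end{Remark}

\begin{Proposition}\label{structure}\
\begin{enumerate}
\item $\A$ is an irreducible normal variety of dimension $n+\delta$. The set $B$ has codimension at least three, and the maps $x_i$ are smooth outside $B$.
\item The $D_{ij}$ are three distinct prime divisors.
\item $\A_x$ is irreducible of dimension $\delta$ for $x$ outside a closed subset of $X$ of codimension at least two.
\item For $e\geq1$ let $X_e=\{x\in X:\dim\A_x\geq\delta+e\}$. Then $x_1^{-1}(X_e)$ has codimension at least $e+2$ in $\A$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The map $\A\to\A_2$ forgetting $x_1$ has fibres of dimension at most one. So Lemma \ref{critical} yields, for $k\geq1$,
\begin{equation}\label{estimate}
\dim\{\xi\in\A:k(x_2+x_3)\geq k\}\leq n+\delta-k-2.
\end{equation}
Together with Lemma \ref{local}, this shows that $\A$ is a local complete intersection of pure dimension $n+\delta$, smooth over $X$ outside the set $B_{23}$ of codimension at least three. In particular $\A$ is normal and all its components dominate $X$. By Remark \ref{vector}, $D_{23}$ is a Cartier divisor, smooth outside $B_{23}$, so it is normal too.

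Let $x\in X$ be arbitrary. The map $x_2$ sends $D_{23}\cap\A_x$ to $\tau^{-1}(x)=\{y:x\in T_y\}$, and there is exactly one point over each $y\neq x$. The fibre over $y=x$ consists of the lines having contact of order at least three with $X$ at $x$. It is the zero locus in $\p^{n-1}$ of the $c$ quadrics of $II_x$, which is non-empty and connected because $n-1>c$. By Lemma \ref{tangent}, $D_{23}\cap\A_x$ is non-empty and connected. Hence $D_{23}$ is connected, so irreducible. It has points with $x_1\neq x_2$, and (2) follows.

For $x$ outside a closed subset of codimension at least two, \eqref{estimate} gives $\dim(B_{23}\cap\A_x)\leq\delta-2$. Then $\A_x$ is a normal local complete intersection of pure dimension $\delta$. We claim that each of its components $G$ meets $D_{23}$. Otherwise Lemma \ref{collision}, which applies since $\delta>3$, shows that $G\subseteq D_{12}$, say. A general point of $G$ is then of the form $(\ell;x,x,y)$ with $y\neq x$, $y\in T_x$ and $T_x+T_y=W$. But in this case $X\cap\p(T_x)$ has dimension $n-c=\delta-1$ at $y$, while $y$ determines the point of $G$. This contradiction proves the claim. Thus $\A_x$ is connected and normal, which gives (3) and completes the proof of (1).

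Finally, let $X'$ be a component of $X_e$, of codimension $b$ in $X$. Let $\delta+e'$ be the dimension of $\A_x$ for general $x\in X'$, so that $e'\geq e$. On the components of $\A_x$ of this dimension we have $k(x_2+x_3)\geq e'$ by Lemma \ref{local}. Hence
\[n-b+\delta+e'\leq n+\delta-e'-2\]
by \eqref{estimate}. The left side bounds the dimension of every subvariety of $\A$ with image $X'$. The same argument applies to every irreducible closed subset $X'\subseteq X_e$, and (4) follows.
\end{proof}

Let $\cZ=\p(\cL)=\{(\xi,p):\xi\in\A,\ p\in\ell\}$ and let $\theta:\cZ\to\p^N$ be the projection. Its image is $\Tri(X)$, which is therefore irreducible.

\begin{Definition}
A triple $\xi\in\A$ is {\it ordinary} if it lies outside $B$ and its points are distinct. For such a triple we set
\[C(\xi)=\{H\in\operatorname{Hom}(L,L^\perp):H(x_i)\in T_{x_i}^\perp\text{ for }i=1,2,3\}.\]
\end{Definition}

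\begin{Lemma}\label{pencil}
Let $\xi$ be ordinary and let $p\in\ell$ be different from the $x_i$.
\begin{enumerate}
\item The map $H\mapsto H(p)$ identifies $C(\xi)$ with the annihilator of the image of $d\theta$ at $(\xi,p)$.
\item The map $H\mapsto H(x_1)$ is injective on $C(\xi)$. Its image contains every linear form vanishing on $T_{x_1}$ and on all the lines of $\A_{x_1}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Scale the vectors so that $x_1+x_2+x_3=0$. First order deformations of $\xi$ are given by the triples $v_i\in T_{x_i}$ with $v_1+v_2+v_3=0$. Write $p=\sum a_ix_i$; the $a_i$ are distinct. The image of $d\theta$ is spanned by $L$ and the vectors $\sum a_iv_i$. So $h\in L^\perp$ kills it if and only if there is $h'\in W^*$ with
\begin{equation}\label{relation}
a_ih-h'\in T_{x_i}^\perp\qquad(i=1,2,3).
\end{equation}
Such an $h'$ lies in $L^\perp$, and it is unique because $T_{x_2}+T_{x_3}=W$. Now the formula
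\[H(x_i)=\frac{a_ih-h'}{\prod_{j\neq i}(a_i-a_j)}\]
gives a bijection between pairs $h,h'\in L^\perp$ and linear maps $H:L\to L^\perp$, under which $H(p)=h$. This proves (1).

Put $h_1=a_1h-h'$. Conditions \eqref{relation} say that $h_1$ kills $T_{x_1}$ and that $h=h_1/(a_1-a_i)$ on $T_{x_i}$ for $i=2,3$. Thus $h_1$ determines $h$. Moreover, a form $h_1\in(T_{x_1}+L)^\perp$ arises in this way as soon as it kills $T_{x_2}\cap T_{x_3}$. For $v$ in this intersection, $(0,v,-v)$ is tangent to the fibre $\A_{x_1}$, which is smooth at $\xi$. If $h_1(x_2)=0$ on the whole fibre, then $h_1(v)=0$. This proves (2).
\end{proof}

\section{Tangent hyperplanes along a cone of trisecant lines}\label{cone}

In this section $R$ is either $\A$ or a prime divisor of $\A$ different from the $D_{ij}$. We assume that its lines sweep out a variety $V\neq\p^N$. Let $p\in V$ be general, and let $F$ be the normalization of an irreducible component of $\{\xi\in R:p\in\ell\}$. Then
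\begin{equation}\label{dimF}
\dim F=\dim R+1-\dim V\geq c+2,\qquad\text{and}\quad\dim F\geq c+3\ \text{ if }R=\A.
\end{equation}

Since $p$ is general, a given closed subset of codimension $m$ of $\p(\cL_{|R})$ cuts out a subset of codimension at least $m$ on $F$. Proposition \ref{structure} therefore gives:
\begin{enumerate}
\item[(a)] a general point of $F$ is an ordinary triple whose points differ from $p$, and $\A_{x_1}$ is irreducible there;
\item[(b)] the preimage of $B$ and the sets $\{x_i=x_j=p\}$ have codimension at least two in $F$;
\item[(c)] for $e\geq1$, the set $\{x_1\in X_e\}$ has codimension at least $e+1$ in $F$.
\end{enumerate}
A point $x_1\neq p$ determines the line, so the fibres of $x_1:F\to X$ away from $p$ have dimension at most two. Hence
\begin{equation}\label{dimZ}
Z:=x_1(F)\quad\text{has dimension at least }c.
\end{equation}

We fix a linear form $h$ which kills the image of $d\theta$ at $(\xi,p)$ for general $\xi\in F$.

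\begin{Proposition}\label{propagation}
There is a unique homomorphism $H:\cL\to W^*\otimes\O_F$ of bundles on $F$ such that $H(p)=h$ and $H(x_i)\in T_{x_i}^\perp$ for $i=1,2,3$.
\end{Proposition}

\begin{proof}
Fix $i\neq j$ and put $\eta=x_i+x_j$. Since $H^0(\eta,\O(1))=L^*$, the spaces
\[H^0(\eta,\cN^*(2))\subset H^0(\eta,W^*\otimes\O(1))=\operatorname{Hom}(L,W^*)\]
form a subbundle $\mathcal K$ of $\cL^*\otimes W^*$ on $F$. Let $U_{ij}\subseteq F$ be the open set where $k(\eta)=0$ and $p\notin\eta$. An element of a fibre of $\mathcal K$ vanishing at $p$ has the form $\lambda\otimes h_0$ with $\lambda(p)=0$. On $U_{ij}$ the form $\lambda$ is invertible along $\eta$, so $h_0\in K(\eta)=0$. Thus evaluation at $p$ embeds $\mathcal K$ as a subbundle of $W^*\otimes\O$ over $U_{ij}$.

By (a) and Lemma \ref{pencil}, the constant section $h$ lies in this subbundle at the general point, hence on all of $U_{ij}$. It lifts to a unique section of $\mathcal K$ there. The sections obtained from the three pairs agree at a general point with the element of $C(\xi)$ given by Lemma \ref{pencil}, so they glue. By (b) the complement of the union of the $U_{ij}$ has codimension at least two. Since $F$ is normal, $H$ extends to $F$. The conditions imposed on $H$ are closed.
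\end{proof}

We now use $H$ to define a function of degree two on the lines joining $Z$ to $X$. For $a\in F$ write $x=x_1(a)$, and write $H_a$ for the value of $H$ at $a$. The variety $F\times_X\A_2$, formed with respect to the first points, is the blow-up of $F\times X$ along the graph of $x_1$. It is smooth over $F$ with irreducible fibres. Let $\cJ$ be the tautological $\p^1$-bundle on it coming from $\A_2$. A point of $\cJ$ consists of $a\in F$, a pair $(\ell';x,y)\in\A_2$ and a point $q\in\ell'$. The variety $\cJ$ is irreducible, normal and projective. Let $\pi:\cJ\to\p^N$ be the map given by $q$. For $y\neq x$ set
\begin{equation}\label{phi}
\varphi(\alpha x+\beta y)=\alpha\beta\,H_a(x)(y).
\end{equation}
This does not depend on the scaling of $x$ and $y$.

\begin{Lemma}\label{regular}
Formula \eqref{phi} defines a section $\varphi\in H^0(\cJ,\pi^*\O(2))$, which vanishes where $q=x$ and where $q=y$.
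\end{Lemma}

\begin{proof}
Near the exceptional divisor, choose $x$ and $y$ in a fixed affine hyperplane of $W$ and write $y=x+\varepsilon v$. Here $\varepsilon$ is a local equation of that divisor and $x,v$ is a frame of the tautological bundle. Since $H_a(x)$ kills $T_x$, we have $H_a(x)(y)=\varepsilon^2w$ with $w$ regular. Then
\[\varphi(\lambda x+\mu v)=(\varepsilon\lambda-\mu)\,\mu\,w.\qedhere\]
\end{proof}

\begin{Theorem}\label{vanishing}
Let $a\in F$, let $x=x_1(a)$, and let $(\ell';x,y,z)$ be any point of $\A_x$. Then $\varphi$ vanishes at the point of $\cJ$ given by $a$, $(\ell';x,y)$ and $q=z$. Consequently:
\begin{enumerate}
\item $\varphi$ vanishes at every point of $\pi^{-1}(X)$;
\item if $x,y,z$ are distinct, then $H_a(x)$ vanishes on $\ell'$.
\end{enumerate}
\end{Theorem}

\begin{proof}
The data in the statement are parametrized by $\cP=F\times_X\A$, formed with respect to the first points. We show first that $\cP$ is irreducible. By Lemma \ref{local}, each of its components has dimension at least $\dim F+\delta$. Suppose that a component has image $F'\subset F$ of codimension $e\geq1$. Then $x_1(F')\subseteq X_e$, which contradicts (c). So all components dominate $F$, and the general fibre over $F$ is irreducible by (a).

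Give $\cP$ the reduced structure and consider the map $z:\cP\to X$. Pulling back $\varphi$, we obtain $\psi\in H^0(\cP,z^*\O_X(2))$. By Lemma \ref{regular}, $\psi$ vanishes on the closed set $\cP_0=\{y=z\}$.

The set $\cP_0$ maps onto $X$. Indeed, for $y\in X$ the linear space $\p(T_y)$ has codimension $c$, so it meets $Z$ by \eqref{dimZ}. For general $y$ we can choose a point $x=x_1(a)$ of the intersection with $x\neq y$. Then $a$ and $(\langle x,y\rangle;x,y,y)$ give a point of $\cP_0$ over $y$.

Let $\cP\to X'\to X$ be the Stein factorization of $z$. The variety $X'$ is irreducible and finite over $X$, so $\cP_0$ maps onto $X'$ as well. The section $\psi$ is pulled back from $X'$ and vanishes on $\cP_0$. Hence $\psi=0$.

For (1), consider a point of $\cJ$ with $q\in X$. If $q$ equals $x$ or $y$, we apply Lemma \ref{regular}. Otherwise $(\ell';x,y,q)\in\A_x$, and we apply what was just proved. For (2), write $z=\alpha x+\beta y$ with $\alpha\beta\neq0$. Then \eqref{phi} gives $H_a(x)(y)=0$.
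\end{proof}

\section{The trisecant variety and the triple locus}\label{applications}

\begin{Theorem}\label{main}
Let $X\subset\p^N$ be a smooth irreducible non-degenerate variety of dimension $n$ and codimension $c\geq2$, with $n\geq 3c$. Then $\Tri(X)=Q(X)$, and this is an irreducible normal complete intersection of $h^0(\I_X(2))\leq c$ quadrics.
\end{Theorem}

\begin{proof}
Put $V=\Tri(X)\subseteq Q(X)$. We may assume $V\neq\p^N$. Let $p\in V$ be general and let $h$ be any linear form vanishing on the tangent space to $V$ at $p$. We shall construct a quadratic form $Q$ such that
\begin{equation}\label{goal}
Q_{|X}=0,\qquad \partial_pQ=h,
\end{equation}
where $\partial_p$ is the derivative along the vector $p$. It will follow that $h^0(\I_X(2))\geq\operatorname{codim}V$. By Proposition \ref{envelope}, $Q(X)$ is then irreducible of dimension at most $\dim V$, and the theorem follows.

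Apply Section \ref{cone} with $R=\A$. As $\cZ$ is normal, so is the general fibre of $\theta:\cZ\to V$, and $F$ is one of its connected components. The image of $\pi$ contains $\p(T_x)$ for all $x\in Z$. So $\pi$ is surjective by \eqref{dimZ} and Lemma \ref{tangent}. Let $\cJ\to Y\to\p^N$ be its Stein factorization, and let $d$ be the degree of $Y$ over $\p^N$. The section $\varphi$ descends to the irreducible normal variety $Y$. Define
\[Q=\tfrac1d\operatorname{Trace}_{Y/\p^N}(\varphi)\in H^0(\p^N,\O(2)).\]
The value of $dQ$ at a point is the sum of the values of $\varphi$ at its preimages, counted with multiplicities. So $Q$ vanishes on $X$ by Theorem \ref{vanishing}.

It remains to compute $\partial_pQ$. Where $Y\to\p^N$ is \'etale, $\varphi$ is locally a homogeneous function of degree two of $q\in W$. We claim that
\begin{equation}\label{derivative}
\partial_p\varphi(q)=h(q).
\end{equation}
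By Lemma \ref{collision}, $F$ meets $D_{12}$. Let $D$ be a component of the intersection. It is a divisor in $F$, so $\dim D\geq c+2$ by \eqref{dimF}, and $x_1$ is not constantly $p$ on it by (b). Hence $\dim x_1(D)\geq c$. By Lemma \ref{tangent} the part of $\cJ$ lying over $D$ maps onto $\p^N$, hence onto $Y$. So it suffices to prove \eqref{derivative} at $q=x+y$, where $x$ represents $x_1(a)$ for a general $a\in D$, and $y$ is a general vector in the cone over $X$.

The variety $F$ is smooth at $a$. Let $v$ be the vector of Remark \ref{vector} for the pair $x_1,x_2$. It keeps the line fixed, so it is tangent to $F$. The transposition $\iota$ of $x_1$ and $x_2$ fixes $a$, hence preserves $F$, and $d\iota(v)=-v$. Choose near $a$ a frame $p,w$ of $\cL$ depending only on the line, and write $x=w+t_1p$. We may scale $v$ so that $dt_1(v)=1$. Both $w$ and $H(w)$ are invariant under $\iota$, the latter by the uniqueness in Proposition \ref{propagation}. Their derivatives along $v$ therefore vanish. It follows that $x$ has derivative $p$ along $v$, and $H(x)=H(w)+t_1h$ has derivative $h$. Differentiating $\varphi(x+y)=H(x)(y)$ along $v$ with $y$ fixed, we get
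\[\partial_p\varphi(q)=h(y)=h(q),\]
since $h$ vanishes on the line through $p$ and $x$. This proves \eqref{derivative}. Taking the trace gives \eqref{goal}.
\end{proof}

Since $N-1-4(c-1)=n-3c+3$, we obtain the first part of the conjecture of Gruson and Peskine for $k=3$. The case $c=1$ is trivial.

\begin{Corollary}\label{GPconj}
Let $X\subset\p^N$ be a smooth irreducible variety of codimension $c$ lying on no quadric. If $N-1-4(c-1)>2$, then the trisecant lines to $X$ fill $\p^N$.
\end{Corollary}

Chern classes of twists of the normal bundle were used to count multisecant lines in \cite{Ran} and \cite{Br}. Theorem \ref{main} turns such a count into a count of equations. Let $\zeta$ be the hyperplane class of $X$. By Barth's Theorem $c_i(\cN)=\nu_i\zeta^i$ with $\nu_i\in\mathbb Q$. Put
\[e(t)=\sum_{i=0}^c\nu_i(-t)^{c-i}.\]
For a complete intersection of type $(d_1,\ldots,d_c)$ this is $\prod(d_i-t)$.

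\begin{Corollary}\label{chern}
If $n\geq 3c$, then $\Tri(X)$ is swept out by lines having contact of order at least three with $X$, and $h^0(\I_X(2))$ is the multiplicity of $2$ as a root of $e(t)$. In particular, $X$ is a complete intersection of quadrics if and only if $e(t)=(2-t)^c$.
\end{Corollary}

\begin{proof}
Such lines pass through every point of $X$. If $p\in\Tri(X)\setminus X$, the fibre $\theta^{-1}(p)$ has dimension at least $n+\delta+1-N\geq2$, and each line occurs in it finitely many times. Two applications of Lemma \ref{collision} give a point of it with $x_1=x_2=x_3$. This proves the first assertion.

Let $m$ be the multiplicity of the root $2$. Let $P\subset\p^N$ be a general linear space of dimension $s\leq c-1$; it does not meet $X$. On $\tau^{-1}(P)$ the expression $II_y(q,q)$ is a section of $\cN(-2)\otimes\tau^*\O(2)$. It vanishes exactly when $\langle y,q\rangle$ has contact of order at least three at $y$. So it has zeros if and only if $P$ meets $\Tri(X)$. Since $D_{12}\cap D_{23}$ has dimension $2n-c-1$ and $P$ is general, the zero locus is empty or of codimension $c$. Hence it is non-empty if and only if the top Chern class
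\[\sum_{i=0}^{c}\frac{e^{(i)}(2)}{i!}\,(-2\omega)^i\,\zeta^{c-i}\]
is non-zero, where $\omega$ is the pull-back of the hyperplane class of $P$.

If $s<m$ this class vanishes, because $\omega^{s+1}=0$. If $s=m$ it is a non-zero multiple of $\omega^m\zeta^{c-m}$. This is not zero, because $\omega^m$ is the class of a fibre of $\tau$, of dimension $n-c\geq c$. As $X\subseteq\Tri(X)$, we conclude that $\Tri(X)$ has codimension $m$. Now apply Theorem \ref{main}.
\end{proof}

Finally we apply Section \ref{cone} to a divisor. The {\it triple locus} of the projection of $X$ from $p$ is the set of trisecant lines through $p$, regarded as a subset of $\p^{N-1}$.

\begin{Theorem}\label{triple}
Suppose $n\geq 3c$ and let $p\in\p^N$ be general. If $X$ lies on a quadric, the triple locus of the projection from $p$ is empty. Otherwise it is irreducible of dimension $n-2c+2$, and so is the variety $\theta^{-1}(p)$ of ordered triples.
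\end{Theorem}

\begin{proof}
The first case is clear. In the second, $\theta$ is surjective by Theorem \ref{main}, and its general fibre is normal of pure dimension $n+\delta+1-N=n-2c+2$. By generic smoothness and Lemma \ref{pencil}, we have $C(\xi)=0$ for general $\xi\in\A$.

Suppose the general fibre is reducible, hence disconnected. By purity, the finite part of the Stein factorization of $\theta$ is ramified along a divisor. So there is a prime divisor $\cZ'\subset\cZ$ which maps onto a hypersurface $V$ and along which $d\theta$ is not surjective. By Lemma \ref{pencil} it cannot dominate $\A$. It is therefore the preimage of a prime divisor $R\subset\A$, whose lines sweep out $V$. We have $R\neq D_{ij}$, because the lines of $D_{ij}$ fill $\p^N$ by Corollary \ref{chern}.

We may assume that $x_1(R)=X$. If $x_2(R)=X$, exchange the indices. If not, $X'=x_2(R)$ is a divisor and $R=x_2^{-1}(X')$, by parts (1) and (3) of Proposition \ref{structure}. The divisor $X'$ is ample by Barth's Theorem, so it meets the positive dimensional set $x_2(\A_x)$ for general $x$. Hence $x_1(R)=X$.

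Take now a general point of $V$ as the point $p$ of Section \ref{cone}, and let $h$ be an equation of the tangent hyperplane to $V$ there. At a general point of $F$ the image of $d\theta$ is a proper subspace containing this hyperplane, so $h$ kills it. For general $a\in F$, the point $x=x_1(a)$ is general in $X$, and $H_a(x)\neq0$ by part (2) of Lemma \ref{pencil}. The form $H_a(x)$ kills $T_x$. By Theorem \ref{vanishing} it vanishes on the general line of $\A_x$, hence on all of them. Part (2) of Lemma \ref{pencil} then gives $C(\xi)\neq0$ for general $\xi\in\A_x$, a contradiction.
\end{proof}

\begin{Remark}\label{sharp}
The elliptic quintic scroll in $\p^4$ lies on no quadric, and its trisecant lines sweep out a quintic hypersurface, see \cite{Aure,GP}. It has $n=3c-4$, so the best value of $\phi(3)$ is at least $-1$.

For $n=3c-3$ the other conclusions already fail. The Grassmannian $\mathbb G(1,4)\subset\p^9$ has codimension three and is cut out by five independent quadrics. The Palatini scroll in $\p^5$ has a reducible triple curve, see \cite{DMS}. So the bound $3c$ in Theorems \ref{main} and \ref{triple} cannot be replaced by $3c-3$. We leave open whether $3c-2$ suffices.
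\end{Remark}

\end{document}
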